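\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\title[Anti-self-dual metrics after one blow-up]{Anti-self-dual metrics on elliptic surfaces and their knot surgeries after one blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\ptl}{\partial}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\bCP}{\overline{\mathbf{CP}}{}^2}
\newcommand{\RR}{\mathbf R}
\newcommand{\cC}{\mathscr C}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\proofend}{\hfill$\square$}
\newcommand{\vsp}{\vspace{3mm}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{example}[prop]{Example}

\begin{document}

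\begin{abstract}
We prove that every non-minimal elliptic surface with $b_1=0$ admits an anti-self-dual metric, and that so does the one-point blow-up of the Fintushel--Stern manifold $E(n)_K$ for every $n$ and every knot $K$.
Thus for these manifolds the number of blow-ups in Taubes' existence theorem can be taken to be one.
It follows that a simply connected topological 4-manifold can have infinitely many smooth structures, each of which admits a self-dual metric.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{LB91} C. LeBrun showed how to produce self-dual metrics from hyperbolic geometry.
The input is a positive harmonic function $V$ on a hyperbolic 3-manifold, and the output is an invariant self-dual metric on a $U(1)$-bundle over it.
A constant function gives a conformally flat product, and a function on hyperbolic space with $n$ poles gives his metrics on $n\CP^2$.
Other hyperbolic manifolds were used in \cite{LB91b,Ki}.
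The deformation theory of these metrics is unusually accessible.
For instance N. Honda \cite{Ho} computed the deformation and obstruction spaces of the toric LeBrun metrics by filtering the tangent sheaf of the twistor space along the $U(1)$-action, and he obtained from this many new $U(1)$-invariant self-dual metrics on $n\CP^2$.

For other 4-manifolds the basic existence theorem is due to Taubes \cite{Ta}.
As our main examples are complex surfaces, we use the orientation in which the metrics are anti-self-dual; reversing it makes them self-dual.
Taubes proved that for any closed oriented 4-manifold $M$, the blow-up $M\#k\bCP$ admits an anti-self-dual metric when $k$ is large.
The number $k$ given by the proof depends on the geometry of an auxiliary metric, and is not bounded in terms of the homeomorphism type of $M$.
Explicit values have been found in special cases.
Donaldson and Friedman \cite{DF} treated blow-ups of the K3 surface with $k\ge 3$.
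For $\CP^2$, LeBrun and Singer \cite{LS} obtained $k\ge 14$, and Rollin and Singer \cite{RS} improved this to $k\ge 10$, which is one blow-up of the rational elliptic surface $E(1)$.
We know of no explicit value in the literature for a simply connected properly elliptic surface.

In this paper we show that {\em a single blow-up is enough for every elliptic surface with $b_1=0$, whatever its Euler number and its multiple fibers are.}
We also show that {\em a single blow-up is enough for the manifold $E(n)_K$ obtained by knot surgery \cite{FS}, for every $n\ge1$ and every knot $K$.}
So the number of blow-ups need not grow with the complexity of the smooth structure.
Consequently, {\em for $n\ge 1$ and $l\ge 10n$, the topological manifold $(2n-1)\CP^2\#l\bCP$ has infinitely many smooth structures which admit anti-self-dual metrics.}
These are special cases of Theorem \ref{thm-main}, which applies to Kummer-type quotients of $Y\times S^1$, where the only restriction on the 3-manifold with involution $Y$ is homological.
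In that theorem the number one cannot be lowered.
We do not obtain a bound for arbitrary 4-manifolds, and we do not decide whether minimal properly elliptic surfaces admit anti-self-dual metrics.

The construction uses LeBrun's ansatz twice.
The 3-manifold $Y$ is usually not hyperbolic, but it has a hyperbolic metric with a small cone angle $2\pi/m$ along a suitable link.
The product with a short circle is then conformally flat, with singularities along tori.
Near such a torus the same conformal structure comes from the ansatz in a second way, in which the fiber is the meridian of the link.
In this second description we give $V$ one pole.
At the right position the pole removes the cone singularity exactly, and it adds one copy of $\bCP$.
The gluing error is smaller than every power of $1/m$.
The metrics collapse as $m\to\infty$, and the main point is to bound the inverse of the linearized equation by a fixed power of $m$.
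For this we factor the obstruction operator into first order operators, in analogy with the filtration used in \cite{Ho}.

The use of Kummer-type quotients is taken from \cite{LS}, and the final perturbation argument is of the kind introduced by Floer \cite{Fl}.
Gluing conformally flat pieces with small cone angles has a three-dimensional precedent in the work of Luo \cite{Lu}.
On the conformally flat part our estimate is a form of the Bochner argument for the rigidity of hyperbolic 3-manifolds (cf.\ \cite{HK}).

\section{Computation of the obstruction operator}

\noindent\textbf{(2.1)}
Let $g$ be a metric on an oriented 4-manifold.
For a trace-free symmetric endomorphism $\gamma$ of the tangent bundle put $g_\gamma=g(e^\gamma\cdot,\cdot)$.
By the isometry $e^{\gamma/2}$ we regard $W^+(g_\gamma)$ as a section of the bundle $S^2_0\Lambda^+$ of $g$.
Let $D$ be the derivative of $\gamma\mapsto W^+(g_\gamma)$ at $\gamma=0$, and $D^*$ its formal adjoint.
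The operator $D^*$ has order two and injective symbol.
It is conformally covariant: if $g$ is replaced by $fg$ and the endomorphism $U$ of $\Lambda^+$ by $f^{-1}U$, then $|D^*U|$ is multiplied by $f^{-2}$.
We always transform $U$ in this way under a conformal change.

Let $\omega_1,\omega_2,\omega_3$ be a local orthogonal frame of $\Lambda^+$ of length $\sqrt2$.
We sum over repeated indices.
The Levi-Civita connection $A$ on $\Lambda^+$ is characterized by
$$d_A\omega_i=d\omega_i+\epsilon_{ijk}A_j\wedge\omega_k=0.$$
Indeed the map $(c_j)\mapsto(\epsilon_{ijk}c_j\wedge\omega_k)$ from triples of 1-forms to triples of 3-forms is bijective.
If $(F_i)$ is the curvature of $A$, then $U_{ij}F_i\wedge\omega_j$ is a non-zero constant times $\langle U,W^+\rangle\vol_g$.
Given $U$, define 1-forms $c_j$ by
\begin{equation}\label{eqn-c}
\epsilon_{ijk}c_j\wedge\omega_k=d_A(U_{ij}\omega_j).
\end{equation}
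A trace-free variation of the metric amounts to a variation of the $\omega_j$ by anti-self-dual forms $\gamma_j$.
The variation $A'$ of the connection satisfies $d_A\gamma_j+\epsilon_{jik}A'_i\wedge\omega_k=0$.
So for compactly supported $U$ the variation of $\int U_{ij}F_i\wedge\omega_j$ is
$$
\int A'_i\wedge d_A(U_{ij}\omega_j)+U_{ij}F_i\wedge\gamma_j
=\int -c_j\wedge d_A\gamma_j+U_{ij}F_i\wedge\gamma_j .
$$
Hence, up to a non-zero constant which we ignore,
\begin{equation}\label{eqn-adj}
(D^*U)_j=(U_{ij}F_i-d_Ac_j)^-.
\end{equation}

\vsp\noindent\textbf{(2.2)}
Let $(B,h)$ be an oriented hyperbolic 3-manifold and $V$ a positive harmonic function on it.
Let $\theta$ be a connection form on a circle bundle over $B$ with $d\theta=-*dV$.
LeBrun's metric is
\begin{equation}\label{eqn-ansatz}
g=Vh+V^{-1}\theta^2,
\end{equation}
oriented by $\theta\wedge\vol_h$.
For an oriented orthonormal coframe $(e_i)$ of $h$, the forms
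$$\omega_i=\theta\wedge e_i+V*e_i,\qquad \omega_i^-=\theta\wedge e_i-V*e_i$$
are frames of $\Lambda^+$ and $\Lambda^-$.
The Levi-Civita connection of $h$ satisfies $d_A\omega_i=0$.
So $\Lambda^+$ is the pull-back of $T^*B$ with its connection, and $F_i=*e_i$.
In particular $W^+=0$.

We regard $U$ as a section of the pull-back of $S^2_0T^*B$.
A dot denotes the derivative along the vertical vector field on which $\theta=1$, and $\nabla_k$ denotes the horizontal covariant derivative.
We use $\nabla$ to define $\dv$ and $\curl$, and let these act on a matrix row by row:
$$(\dv S)_i=\nabla_jS_{ij},\qquad(\curl S)_{il}=\epsilon_{lkj}\nabla_kS_{ij}.$$
We also write $(\nabla\zeta)_{ij}=\nabla_j\zeta_i$, $S^\times_i=\epsilon_{ijk}S_{jk}$ and
$$\cC\psi=\curl\psi-V\dot\psi .$$
The operator $\curl$ commutes with the vertical derivative, and it is formally self-adjoint for the measure $\theta\wedge\vol_h$.

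\begin{prop}\label{prop-op}
Put $\zeta=V^{-1}\dv U$.
In the frames $\omega_j\otimes\omega^-_l$, the tensor $VD^*U$ is a non-zero constant times the matrix
\begin{equation}\label{eqn-P}
P(U)=(\cC^2+1)U+V^2\nabla(V^{-1}\zeta).
\end{equation}
Moreover
\begin{equation}\label{eqn-zeta}
\tr P(U)=2V\dv\zeta,\qquad P(U)^\times=-2V\cC\zeta.
\end{equation}
\end{prop}

\noindent Proof.
For any matrix $S$ the definitions give
\begin{equation}\label{eqn-id}
\tr\curl S=-\dv S^\times,\qquad(\curl S)^\times=\nabla\tr S-\dv S+\curl S^\times .
\end{equation}
Put $\eta=\dv U$ and $T=\cC U$.
Then $\tr T=0$ and $T^\times=-\eta$.
The right side of \eqref{eqn-c} is
$$-\theta\wedge T_{il}*e_l+V\eta_i\vol_h .$$
For $c_j=S_{jl}e_l+p_j\theta$ the left side is
$$\theta\wedge(V\epsilon_{ijl}p_j+S_{li}-\delta_{il}\tr S)*e_l+VS^\times_i\vol_h .$$
Hence $-c_j=T_{jl}e_l+V^{-1}\eta_j\theta$.
Using $d\theta=-*dV$ we find
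$$-d_Ac_j\wedge\omega_l^-=\big((\cC T)_{jl}+V^2\nabla_l(V^{-2}\eta_j)\big)\,\theta\wedge\vol_h .$$
Also $U_{ij}F_i\wedge\omega_l^-=U_{jl}\,\theta\wedge\vol_h$ and $\vol_g=V\theta\wedge\vol_h$.
So \eqref{eqn-adj} gives \eqref{eqn-P}.

Since $U$ is symmetric and $F_i=*e_i$, we have $d_A^2(U_{ij}e_j)=0$.
The horizontal part of this identity reads $(\dv\curl U)_i=\dot U_{il}\nabla_lV$.
Therefore $\dv T=-V\dot\eta$, and \eqref{eqn-id} yields
$$\tr\cC T=\dv\eta,\qquad(\cC T)^\times=2V\dot\eta-\curl\eta .$$
The last term of \eqref{eqn-P} contributes $V^2\dv(V^{-2}\eta)$ and $-V^2\curl(V^{-2}\eta)$ respectively.
Adding, we get \eqref{eqn-zeta}.
\proofend

\section{Construction of approximate solutions}

\noindent\textbf{(3.1)}
Let $Y$ be a closed oriented 3-manifold and $\iota$ an orientation-reversing smooth involution of $Y$ with at most finitely many fixed points.
We assume that
\begin{equation}\label{eqn-hyp}
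Y/\iota\ \text{ is connected and }\ b_1(Y/\iota)=0.
\end{equation}
We allow $Y$ to have two components which are interchanged by $\iota$.
Extend $\iota$ to $Y\times S^1$ by a reflection of $S^1$.
The extension preserves orientation and has isolated fixed points.
We write $M(Y,\iota)$ for the manifold obtained from $(Y\times S^1)/\iota$ by resolving each singular point by a sphere of self-intersection $-2$.

\begin{lemma}\label{lem-link}
There is a knot $L\subset Y$ disjoint from $\iota L$ such that $Y\setminus(L\cup\iota L)$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\noindent Proof.
We use two results of Myers \cite[Theorem 1.1, Lemma 2.1]{My}.
A compact oriented 3-manifold is called excellent if it is Haken, is not a ball, and has no essential disc, annulus or torus.
The first result is that a non-empty proper 1-manifold in a compact connected oriented 3-manifold, which meets every boundary sphere at least twice, is homotopic relative to its end points to one with excellent exterior.
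The second is that a union of excellent manifolds along subsurfaces of their boundaries is excellent, if these subsurfaces and their complements in the boundaries are incompressible and each component of the subsurfaces has negative Euler number.

Choose a function $f$ on $Y$ with $f\circ\iota=-f$ which has $0$ as a regular value.
This is possible because $d\iota=-1$ at the fixed points.
If $Y$ is disconnected take $f=\pm1$.
Put $\Sigma=\{f=0\}$ and $Y_+=\{f\ge0\}$.
Take a generic knot $L'$ which crosses each component of $\Sigma$ at least three times; it is disjoint from $\iota L'$.
By the first result we can replace $(L'\cup\iota L')\cap Y_+$ by a homotopic 1-manifold $J$ with the same end points, whose exterior in each component of $Y_+$ is excellent.
Then $J\cup\iota J$ is again a link of two components interchanged by $\iota$.
Its exterior is excellent by the second result, since the gluing surfaces have at least three holes and their complements are meridional annuli.
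So it is hyperbolic by Thurston's theorem \cite{Th82}.
\proofend

\vsp\noindent\textbf{(3.2)}
Let $Y_m$ be the orbifold with underlying space $Y$ and cone angle $2\pi/m$ along $L\cup\iota L$.
We recall the hyperbolic Dehn filling theorem \cite{Th,NZ}.
For large $m$ the orbifold $Y_m$ has a hyperbolic metric $h_m$.
It is the union of two tubes of radius $\log m+O(1)$ about the singular geodesics and a part which converges smoothly to a compact core of $Y\setminus(L\cup\iota L)$.
In the tube about $L$ we have
$$h_m=dr^2+\cosh^2r\,dt^2+\sinh^2r\,da^2,$$
where $(t,a)$ is taken modulo $(0,2\pi/m)$ and $(\ell,\beta)$.
The ratio of $\ell+i\beta$ to $2\pi i/m$ converges to the modulus of the cusp.
So $\ell$ is comparable to $1/m$, and $\beta=O(1/m)$.

We may assume that $\iota$ is an isometry of $h_m$.
This is clear if $Y$ is disconnected.
Otherwise take a finite characteristic manifold cover of $Y_m$.
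The deck group and a lift of $\iota$ generate a finite group.
A smooth action of a finite group on a closed hyperbolic 3-manifold preserves a hyperbolic metric \cite[Theorem H]{DL}.
This metric descends to $Y_m$, where it is isometric to $h_m$ by Mostow rigidity.

Give $S^1$ a coordinate $b$ of period $2\pi/m$.
The metric $h_m+db^2$ on $Y_m\times S^1$ is conformally flat and $\iota$-invariant.
In the tube define $\rho$ by $\sinh\rho\,\sinh r=1$, so that $\rho=\infty$ on the singular torus $L\times S^1$.
Then
\begin{equation}\label{eqn-flip}
\sinh^2\!\rho\,(h_m+db^2)=h+da^2,\qquad h=d\rho^2+\cosh^2\!\rho\,dt^2+\sinh^2\!\rho\,db^2 .
\end{equation}
The metric $h$ is again hyperbolic.
It is the metric of $B=\mathscr H^3/\Gamma$, where $\Gamma$ is generated by the translation by $\ell$ along a geodesic and the rotation by $2\pi/m$ about it.
Thus the right side of \eqref{eqn-flip} is \eqref{eqn-ansatz} over $B$ with $V=1$ and $\theta=da$.

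Let $g'_m$ be the product of $h_m+db^2$ and a fixed positive function of $r$ which equals $\cosh^{-2}r$ for $r\le1$ and equals $1$ for $r\ge2$.
On $\{\rho\ge1\}$ we have $g_m'=\cosh^{-2}\!\rho\,(h+da^2)$.
Here and below, whatever is done near $L$ is also done near $\iota L$, by means of $\iota$.

\vsp\noindent\textbf{(3.3)}
We call a sequence of numbers indexed by $m$ {\em moderate} if it is $O(m^C)$ for some $C$, and {\em negligible} if it is $O(m^{-N})$ for every $N$.
A sequence of tensors is moderate, or negligible, if each of its $C^j$-norms is so.
The letter $C$ denotes various constants independent of $m$ and $N$.

A sequence of closed Riemannian manifolds has {\em moderate geometry} if the volume is moderate and every point is the center of a coordinate ball of radius $m^{-C}$ on which the metric and its inverse are moderate, uniformly in the point.
In that case the constants in the Sobolev, elliptic and interpolation inequalities are moderate, as one sees by rescaling the balls.
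In particular, a moderate sequence whose $L^2$-norm is negligible is negligible.

The coordinates $(t,a,b)$ are taken modulo a lattice $\Lambda_m\subset\RR^3$ which has a basis of length $O(1/m)$.

\begin{lemma}\label{lem-avg}
Let $I$ be an open interval and $\mathscr P$ a linear differential operator on $I\times\RR^3$ which is independent of $m$, is invariant under $\RR^3$ and has injective symbol.
If $u$ is $\Lambda_m$-periodic and moderate and $\mathscr Pu$ is negligible, then over each compact subinterval of $I$ the difference of $u$ and its mean $\bar u$ over $\RR^3/\Lambda_m$ is negligible.
\end{lemma}

\noindent Proof.
The interior estimates for $\mathscr P$ on $I\times\RR^3$ give $\|u\|_{C^j}\le C_jm^C$ over the subinterval, with an exponent independent of $j$.
Periodicity gives $\|u-\bar u\|_{C^j}\le C_jm^{-1}\|u-\bar u\|_{C^{j+1}}$, and we iterate.
\proofend

\vsp\noindent\textbf{(3.4)}
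Now we remove the singular torus.
Define $\rho_0$ by
\begin{equation}\label{eqn-rho0}
\log\coth\rho_0=\ell\,(1-1/m).
\end{equation}
Then $e^{2\rho_0}$ is comparable to $m$.
Choose $p\in B$ with $\rho(p)=\rho_0$ and put
$$\Phi=1+\sum_{q}\frac{\coth\dist(\cdot,q)-1}2,\qquad V=\frac\Phi m,$$
where $q$ runs over the lifts of $p$ to $\mathscr H^3$.
There are $O(m^2)$ lifts in each unit interval of $t$, and $\dist(\cdot,q)\ge|t-t(q)|$.
So the series converges to a harmonic function on $B\setminus\{p\}$.
With $\delta=\min\{1,\dist(\cdot,p)\}$ we have
\begin{equation}\label{eqn-V}
m^{-C}e^{-2\rho}\delta^{-1}\le V-1/m\le m^C\delta^{-1}.
\end{equation}

The flux of $\Phi$ at $p$ is $2\pi$, and a level torus of $\rho$ has area $(2\pi\ell/m)\sinh\rho\cosh\rho$.
Also $\Phi$ is regular along $\rho=0$ and tends to $1$ as $\rho\to\infty$.
Hence the mean of $V$ over a level torus is
$$\frac1m+\frac1\ell\log\coth\max\{\rho,\rho_0\}.$$
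By \eqref{eqn-rho0} this equals $1$ for $\rho\le\rho_0$.
By Lemma \ref{lem-avg}, $V-1$ is negligible on $\{1\le\rho\le6\}$.

The form $-*dV$ has period $2\pi/m$ around $p$ and period zero on $\{\rho=1\}$.
So it is the curvature of a connection $\theta$ on a bundle over $\{\rho\ge1\}\setminus\{p\}$ whose fibers have period $2\pi/m$.
Over $\{1\le\rho\le6\}$ the curvature has a negligible primitive, so $\theta$ differs negligibly from a flat connection.
By adding constant multiples of $dt$ and $db$ to $\theta$, we give this flat connection the same holonomy as $da$.
We then identify the two bundles over $\{1\le\rho\le6\}$ so that $\theta-da$ is negligible.

As in \cite{LB91}, we compactify the total space by a point over $p$ and a torus over $\rho=\infty$.
We call the result the {\em cap}, and we substitute it for the part $\{\rho\ge1\}$ of $Y_m\times S^1$.
This gives a closed manifold $X_m$ with an involution $\iota$.
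We define an invariant metric $g_m$ on $X_m$ as follows.
Outside the caps it is $g'_m$.
On $\{\rho\ge2\}$ it is $\cosh^{-2}\!\rho\cdot g$, where $g=Vh+V^{-1}\theta^2$.
On $\{1\le\rho\le2\}$ we interpolate by a fixed cut-off function.

\begin{prop}\label{prop-approx}
{\rm(i)} $X_m$ is the equivariant connected sum of $Y\times S^1$ and two copies of $\CP^2$, or two copies of $\bCP$, at a free orbit of $\iota$.

{\rm(ii)} The metrics $g_m$ are smooth and have moderate geometry.

{\rm(iii)} $W^+(g_m)$ is negligible, and so is $g_m-g'_m$ on $\{1\le\rho\le6\}$.

{\rm(iv)} Let $S$ be a section of $S^2_0T^*B$ over $\{\rho\ge\rho_0+1\}$.
Suppose that the section of $S^2_0\Lambda^+$ which it defines for $g_m$ extends smoothly over $\rho=\infty$ and is moderate.
Then the same holds, in orbifold charts, for the section which it defines for $g'_m$.
\end{prop}

\noindent Proof.
(i) The cap has a semi-free circle action with orbit space $T^2\times[1,\infty]$.
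The action has one fixed torus and one isolated fixed point, and the bundle over $\rho=1$ is trivial.
These are the orbit data of the equivariant connected sum of $T^2\times D^2$ and $\pm\CP^2$ at a point of $T^2\times\{0\}$.
Every automorphism of the circle bundle $T^2\times\ptl D^2$ extends over $T^2\times D^2$.
This proves (i).

(iii) This follows from the construction, since $g$ and $g'_m$ are anti-self-dual.

(ii) Outside the caps the assertion follows from (3.2).
On any set of the form $\{\delta\ge m^{-C},\ \rho\le C\log m\}$ it follows from \eqref{eqn-V}, the derivative estimates for harmonic functions, and the Poincar\'e lemma applied to $*dV$.

Near $p$ use the Hopf map $\RR^4\to T_pB$ and the exponential map, normalized so that $\delta=s^2/2$ for the radius $s$ of $\RR^4$.
On a ball of radius $m^{-C}$ we have $\Phi=s^{-2}+w$ and $m\theta=\sigma+\alpha$, where $\sigma$ is the Hopf connection and $w,\alpha$ are smooth and moderate.
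Thus
$$mg=(1+s^2w)\big(ds^2+s^{-2}\sinh^2(s^2/2)\,g_{S^2}\big)+\frac{s^2}{1+s^2w}(\sigma+\alpha)^2 .$$
Since $s\,ds$, $s^2\sigma$ and $s^4g_{S^2}$ are smooth, this is the Euclidean metric plus a smooth moderate tensor which vanishes at the origin.

Near $\rho=\infty$ use half-space coordinates $(x,y)\in\mathbf C\times\RR_+$ with $|x|^2+y^2=e^{2t}$ and $\cosh\rho=e^t/y$.
We work where $|t|\le1$ and $y\le1/m$, and there $g_m=e^{-2t}y^2g$.
For $q=(x_0,y_0)$ we have
$$\coth\dist(\cdot,q)=\Big(1-\frac{4y^2y_0^2}{(|x-x_0|^2+y^2+y_0^2)^2}\Big)^{-1/2}.$$
Summing over $q$, we get $\Phi=1+y^2w$, where $w$ is now a smooth moderate function of $(x,y^2)$.
Then $*d\Phi$ is a closed, smooth and moderate form in the variables $(x,y^2)$.
So locally $m\theta=d\vartheta+\alpha$, where $\vartheta$ has period $2\pi$ and $\alpha$ is smooth and moderate in $(x,y^2)$.
The metric
$$my^2g=\Phi\,(|dx|^2+dy^2)+\Phi^{-1}y^2(d\vartheta+\alpha)^2$$
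is therefore smooth and moderate in the coordinates $(x,u)$, $u=ye^{i\vartheta}$, and its determinant is $\Phi^2\ge1$.
This proves (ii).

(iv) For the coframe $(dx_1,dx_2,dy)/y$ we have
\begin{align*}
my^2\omega_3&=(d\vartheta+\alpha)\wedge y\,dy+\Phi\,dx_1\wedge dx_2,\\
my^2e^{-i\vartheta}(\omega_1+i\omega_2)&=i\big(d\bar u+\bar u(wy\,dy-i\alpha)\big)\wedge dx .
\end{align*}
These give a smooth moderate frame of $\Lambda^+$.
So the hypothesis says that the matrix $y^{-2}S$, conjugated by the rotation through $\vartheta$ in the first two indices, is smooth and moderate in $(x,u)$.
This condition does not involve $\Phi$ or $\alpha$.
The same computation with $\Phi=1$, $\alpha=0$ and $\vartheta=a$ shows that it is also the condition for $g'_m$.
\proofend

\section{An estimate for the obstruction operator}

\noindent\textbf{(4.1)}
We first treat the closed orbifold $Y_m\times S^1$.
This is the only place where we use the assumption $b_1(Y/\iota)=0$.

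\begin{lemma}\label{lem-closed}
Every $\iota$-invariant section $U$ of $S^2_0\Lambda^+$ of class $C^2$ on $(Y_m\times S^1,g'_m)$ satisfies $\|U\|_{L^2}\le m^C\|D^*U\|_{L^2}$.
\end{lemma}

\noindent Proof.
We may assume that $U$ is smooth and use the metric $h_m+db^2$.
Proposition \ref{prop-op} applies with base $Y_m$, $V=1$ and $\theta=db$.
Here $\|\cC\zeta\|^2=\|\curl\zeta\|^2+\|\dot\zeta\|^2$.
So by \eqref{eqn-zeta} the norms of $\curl\zeta$, $\dv\zeta$ and $\dot\zeta$ are at most $C\|P(U)\|$.
The mean $\zeta^0$ of $\zeta$ over $S^1$ satisfies $\|\zeta-\zeta^0\|\le\|\dot\zeta\|$.
It is an $\iota$-invariant 1-form on $Y_m$, so by \eqref{eqn-hyp} it is orthogonal to the harmonic forms.

By (3.2), $(Y_m,h_m)$ is $m^C$-bi-Lipschitz to a fixed metric on $Y$.
Indeed, on the tubes one can use a map which is linear in $(r,t,a)$.
The positive eigenvalues of the Hodge Laplacian have a min-max description which involves only $d$ and the $L^2$-norms \cite{Do}.
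So on $Y_m$ they are at least $m^{-C}$.
Hence $\|\zeta\|\le m^C\|P(U)\|$.
By the Bochner formula
$$\|\nabla\zeta\|^2=\|\curl\zeta\|^2+\|\dv\zeta\|^2+2\|\zeta\|^2$$
and \eqref{eqn-P}, we get $\|(\cC^2+1)U\|\le m^C\|P(U)\|$.

On the Fourier mode $e^{ijmb}$ we have $\cC\pm i=\curl+i(\pm1-jm)$.
Since $\curl$ is symmetric and $m\ge2$, it follows that $\|(\cC\pm i)\psi\|\ge\|\psi\|$ for all $\psi$.
Thus $\|U\|\le\|(\cC^2+1)U\|$.
\proofend

\vsp\noindent\textbf{(4.2)}
Next we consider the cap.
Let $Q$ be its part over $\{2\le\rho<\infty\}\setminus\{p\}$.
On $Q$ we use the metric $g$, the operators of (2.2) and the measure $\theta\wedge\vol_h$.
Put
$$Q_N=\{2\le\rho\le N\log m,\ \delta\ge m^{-N}\}.$$
We call a sequence of sections $\psi$ over $Q$ {\em small} if it is negligible on $Q_N$ for every $N$.
We call it {\em tame} if its covariant derivatives with respect to $g$ satisfy
$$|(\nabla^g)^j\psi|\le m^{C_j}\delta^{-(j+1)/2}e^{-2\rho}\qquad(j\ge0).$$
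If $\psi$ is tame, then so is $\dot\psi$, and $|\nabla\psi|+|\cC\psi|\le m^C\delta^{-3/2}e^{-2\rho}$.
A small function which is bounded by $m^C\delta^{-2}e^{-4\rho}$ has negligible integral, because the integral over $Q\setminus Q_N$ is $O(m^{C-N})$.

\begin{lemma}\label{lem-cap}
Let $\psi$ be a tame complex vector or matrix on $Q$ which vanishes near $\rho=2$.
Suppose that $(\cC+i\kappa)\psi$ is small, where $\kappa\in\{0,1,-1\}$.
Then $\dot\psi$ is small.
If $\kappa\neq0$, then $\psi$ is small.
\end{lemma}

\noindent Proof.
In integrating $\curl$ by parts between tame sections, the boundary terms are $O(\delta)$ near $p$ and $O(e^{-2\rho})$ near infinity, for fixed $m$.
So they vanish in the limit.
Hence $\int\langle\curl\psi,\psi\rangle$ is real and $\int\langle\curl\psi,\dot\psi\rangle$ is purely imaginary.
The fibers have period $2\pi/m$, so by Fourier expansion $|\int\langle\psi,\dot\psi\rangle|\le m^{-1}\int|\dot\psi|^2$.
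Therefore
$$\int_Q\Big(V-\frac1m\Big)|\dot\psi|^2\le\int_Q|(\cC+i\kappa)\psi|\,|\dot\psi|.$$
The right side is negligible.
By \eqref{eqn-V} and interpolation, $\dot\psi$ is small.
In the same way, taking the imaginary part of the pairing with $\psi$ gives
$$|\kappa|\int_Q|\psi|^2\le\int_Q\big(|(\cC+i\kappa)\psi|+V|\dot\psi|\big)|\psi|,$$
and the right side is again negligible.
\proofend

\vsp\noindent\textbf{(4.3)}
We can now prove the main estimate.

\begin{prop}\label{prop-main}
There is a constant $C$ such that, for all large $m$, the least eigenvalue of $DD^*$ on the $\iota$-invariant sections of $S^2_0\Lambda^+$ over $(X_m,g_m)$ is at least $m^{-C}$.
\end{prop}

\noindent Proof.
Otherwise the least eigenvalue is negligible along a subsequence, to which we pass.
Let $U$ be an invariant eigensection with $\|U\|_{L^2}=1$.
By the elliptic estimates $U$ is moderate.
Since $\|D^*U\|_{L^2}^2$ is the eigenvalue, $D^*U$ is negligible.
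We shall show that $\|U\|_{L^2}\to0$.

By Proposition \ref{prop-approx} (iii), we can apply Lemma \ref{lem-avg} to the operator $D^*$ of $g'_m$.
Thus
\begin{equation}\label{eqn-neck}
\text{on $\{2\le\rho\le5\}$, $U$ differs negligibly from its mean over $(t,a,b)$.}
\end{equation}

On $Q$ we pass to the metric $g$.
By conformal covariance, $|(\nabla^g)^jU|\le m^{C_j}e^{-2\rho}$ and $|D^*U|\le\nu e^{-4\rho}$, where $\nu$ denotes a negligible number.
Let $Z$ be the vertical field with $\theta(Z)=1$.
It is smooth on the cap, and $|Z|_g=V^{-1/2}$.
The horizontal lift of the vector dual to $e_k$ is $\pm VJ_kZ$, where $J_k$ is the almost complex structure given by $\omega_k$.
So $V^{-1}\nabla U$ and $\dot U$ are contractions of $Z\otimes\nabla^gU$.
It follows that $U$, $\nabla U$, $\cC U$ and $\zeta=V^{-1}\dv U$ are tame, and that
\begin{equation}\label{eqn-z1}
|\zeta|\le m^C\delta^{1/2}e^{-2\rho},\qquad|\nabla\zeta|\le m^C\delta^{-1/2}e^{-2\rho}.
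\end{equation}
By \eqref{eqn-zeta} we also have
\begin{equation}\label{eqn-z2}
|\cC\zeta|+|\dv\zeta|\le\nu e^{-4\rho}.
\end{equation}
A superscript $0$ will denote the mean over the fibers of $Q\to B$.
We fix a cut-off function $\chi(\rho)$ which vanishes near $\rho=2$ and equals $1$ for $\rho\ge3$.

\vsp
{\em First we show that $\zeta$ is small.}
By \eqref{eqn-neck} and \eqref{eqn-z2}, Lemma \ref{lem-cap} applies to $\chi(\zeta-\zeta^0)$ with $\kappa=0$.
So $\dot\zeta$, and hence $\zeta-\zeta^0$, is small.

The mean $\zeta^0$ is a 1-form on $\{\rho\ge2\}\subset B$ with $|d\zeta^0|+|\dv\zeta^0|\le\nu e^{-4\rho}$.
Consider the closed and coclosed form $\zeta_*=d\log\coth\rho$.
There is a moderate constant $w$ such that the radial component of $\xi=\zeta^0-w\zeta_*$ has mean zero on $\{\rho=2\}$.
By \eqref{eqn-neck}, this component is negligible there.
Put
$$f=-\int_\rho^\infty\xi(\ptl_\rho)\,d\rho .$$
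By \eqref{eqn-z1}, $f$ is locally Lipschitz and $|f|\le m^Ce^{-2\rho}$.
The coefficients of $dt$ and $db$ in $\xi$ tend to zero at infinity.
So $\xi-df$ is obtained by integrating $d\xi(\ptl_\rho,\cdot)$ from infinity, and $|\xi-df|\le C\nu e^{-4\rho}$.
Integration by parts gives
$$\int_{\rho\ge2}|\xi|^2=\int_{\rho\ge2}\langle\xi,\xi-df\rangle-\int_{\rho\ge2}f\dv\xi-\int_{\rho=2}f\,\xi(\ptl_\rho).$$
All terms on the right are negligible, so $\xi$ is small.

Now evaluate $w\zeta_*=\zeta^0-\xi$ at a point where $\delta=m^{-N}$.
There $|\zeta_*|$ is comparable to $1/m$, while $|\zeta^0|\le m^{C-N/2}$ by \eqref{eqn-z1}.
As $N$ is arbitrary, $w$ is negligible.
Hence $\zeta$ is small.
By \eqref{eqn-P} we conclude that
\begin{equation}\label{eqn-small}
\dv U\ \text{ and }\ (\cC^2+1)U\ \text{ are small.}
\end{equation}

\vsp
{\em Next we transfer $U$ to the orbifold $Y_m\times S^1$.}
For a section $S$ of $S^2_0T^*B$ put
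$$P_0(S)=(\curl^2+1)S+\nabla\dv S .$$
By Proposition \ref{prop-op}, this represents the operator $D^*$ of the conformally flat metric $h+da^2$ on sections independent of $a$.
On such sections $\cC=\curl$, whatever $V$ is.
So \eqref{eqn-small} shows that $P_0(U^0)$ is small.

Let $\ol U$ be the mean of $U^0$ over $(t,b)$.
This mean commutes with $P_0$.
Near $p$ we have $|\nabla U^0|+|\nabla^2U^0|\le m^C\delta^{-3/2}$.
The mean of the function $\delta^{-3/2}\mathbf 1_{\{\delta<m^{-N}\}}$ over a level torus of $\rho$ is $O(m^{C-N/2})$, uniformly in $\rho$.
It follows that $\ol U$ is of class $C^2$ across $\rho=\rho_0$, and that the supremum of $|P_0(\ol U)|$ on $\{2\le\rho\le N\log m\}$ is negligible for every $N$.

The circle acts isometrically on the part $\{\rho\ge2\}$ of the cap, so $U^0$ is smooth and moderate for $g_m$.
The translations in $(t,b)$ are isometries of $g'_m$.
So by Proposition \ref{prop-approx} (iv), $\ol U$ defines a section for $g'_m$ which extends smoothly over the singular torus and is moderate on $\{\rho\ge\rho_0+1\}$.
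The $g'_m$-volume of $\{\rho\ge N\log m\}$ is $O(m^{-2N})$.
Therefore $D^*\ol U$ has negligible $L^2$-norm on the tube $\{\rho\ge2\}$ of $(Y_m\times S^1,g'_m)$.

Define an $\iota$-invariant section $U'$ on $Y_m\times S^1$ as follows.
It is $U$ outside $\{\rho\ge4\}$, it is $\ol U$ on $\{\rho\ge5\}$, and in between we interpolate by a fixed cut-off function.
By \eqref{eqn-neck} and Proposition \ref{prop-approx} (iii), $\|D^*U'\|_{L^2}$ is negligible.
By Lemma \ref{lem-closed}, so is $\|U'\|_{L^2}$.
Hence $U$ is negligible on the complement of $\{\rho\ge4\}$ in $X_m$.

\vsp
{\em Finally we return to the cap.}
We now know that $U$ is negligible on the support of $d\chi$.
So by \eqref{eqn-small}, $(\cC+i)(\cC-i)(\chi U)$ is small.
Applying Lemma \ref{lem-cap} first to $(\cC-i)(\chi U)$ and then to $\chi U$, we find that $U$ is small.
The complement of $Q_N$ in the part $\{\rho\ge2\}$ of the cap has $g_m$-volume $O(m^{C-2N})$, and $U$ is moderate.
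Thus $\|U\|_{L^2}\to0$, which is a contradiction.
\proofend

\section{Existence of the metrics and examples}

\noindent\textbf{(5.1)}
We use the following form of the Kummer-type gluing theorem of LeBrun and Singer \cite{LS}; see \cite{DF,Fl} for the case without fixed points and \cite{KS,AV} for analytic proofs for orbifolds.
Let $X$ be a closed anti-self-dual 4-manifold with an orientation-preserving isometric involution $\iota$ which has at most finitely many fixed points.
Suppose that $X/\iota$ is connected and that $D$ is surjective on $\iota$-invariant sections.
Then the manifold obtained from $X/\iota$ by resolving the singular points by $(-2)$-spheres admits an anti-self-dual metric, and so does its connected sum with any number of copies of $\bCP$.

\begin{thm}\label{thm-main}
Let $Y$ be a closed oriented 3-manifold and $\iota$ an orientation-reversing involution of $Y$ with at most finitely many fixed points.
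Suppose that $Y/\iota$ is connected and $b_1(Y/\iota)=0$.
Then $M(Y,\iota)\#k\bCP$ admits an anti-self-dual metric for every $k\ge1$.
\end{thm}

\noindent Proof.
We work with $\iota$-invariant sections over $(X_m,g_m)$, and write $\|\cdot\|_j$ for the norm of the Sobolev space $L^2_j$.
By Proposition \ref{prop-main} and the elliptic estimates, $G=D^*(DD^*)^{-1}$ is a right inverse of $D$ with $\|G\phi\|_6\le m^C\|\phi\|_4$.
Write
$$W^+\big((g_m)_\gamma\big)=W^+(g_m)+D\gamma+R(\gamma).$$
Since $L^2_4$ is an algebra and the geometry is moderate, we have
$$\|R(\gamma)-R(\gamma')\|_4\le m^C(\|\gamma\|_6+\|\gamma'\|_6)\|\gamma-\gamma'\|_6$$
whenever $\|\gamma\|_6,\|\gamma'\|_6\le m^{-C}$.
Fix a sufficiently large $N$.
As $W^+(g_m)$ is negligible, the map
$$\phi\mapsto-W^+(g_m)-R(G\phi)$$
is a contraction of the ball $\{\|\phi\|_4\le m^{-N}\}$ into itself for large $m$.
Its fixed point gives an invariant anti-self-dual metric $(g_m)_{G\phi}$.
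This metric is smooth, because $(DD^*)^{-1}\phi$ satisfies an elliptic equation of order four.
At the fixed point, the derivative of $\phi\mapsto W^+((g_m)_{G\phi})$ is close to the identity.
So the operator $D$ of the new metric is surjective on invariant sections.

By the signature formula, $X_m$ has non-positive signature.
So the summands in Proposition \ref{prop-approx} (i) are copies of $\bCP$, and the resolution of $X_m/\iota$ is $M(Y,\iota)\#\bCP$.
The gluing theorem completes the proof.
\proofend

\vsp\noindent\textbf{(5.2)}
Let $E^\circ$ be the complement in $E(1)$ of an open tubular neighborhood of a regular fiber.
We use three facts from \cite[\S8.3]{GS}.
Every orientation-preserving diffeomorphism of $\ptl E^\circ$ extends over $E^\circ$.
A relatively minimal elliptic surface with $b_1=0$ is diffeomorphic to a manifold obtained by logarithmic transformations from the fiber sum $E(n)$ of $n\ge1$ copies of $E(1)$.
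The diffeomorphism type of this manifold depends only on $n$ and the multiplicities.

\begin{cor}\label{cor-link}
Let $Y_0$ be a compact connected oriented 3-manifold whose boundary consists of $n\ge1$ tori.
Let $M$ be obtained from $Y_0\times S^1$ by attaching a copy of $E^\circ$ to each boundary component.
If $b_1(M)=0$, then $M\#k\bCP$ admits an anti-self-dual metric for every $k\ge1$.
\end{cor}

\noindent Proof.
The surface $E(1)$ is the resolution of the quotient of $T^2\times\CP^1$ by $(z,w)\mapsto(-z,1/w)$.
Removing a neighborhood of the fiber over $w=0,\infty$, we see that $E^\circ$ is the resolution of $(T^2\times[-1,1]\times S^1)/\pm1$.
Join $Y_0$ to an oppositely oriented copy of itself by $n$ copies of $T^2\times[-1,1]$, in such a way that the interchange of the two copies extends by $-1$ over each $T^2\times[-1,1]$.
This gives a pair $(Y,\iota)$, and $M(Y,\iota)=M$ by the first fact above.
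Moreover $b_1(Y/\iota)=b_1(M)=0$.
So Theorem \ref{thm-main} applies.
\proofend

\begin{cor}\label{cor-ell}
Let $M$ be a compact elliptic surface with $b_1(M)=0$, or let $M=E(n)_K$, where $n\ge1$ and $K$ is any knot in $S^3$.
Then $M\#k\bCP$ admits an anti-self-dual metric for every $k\ge1$.
\end{cor}

\noindent Proof.
We may assume that the elliptic surface is relatively minimal.
Let $\Sigma$ be a sphere with $n$ holes.
In Corollary \ref{cor-link}, the choice $Y_0=\Sigma\times S^1$ gives $E(n)$.
Logarithmic transformations of any multiplicities are realized by Dehn surgeries on circles $\{\mathrm{pt}\}\times S^1$ in $Y_0$.
Knot surgery replaces a neighborhood of such a circle by the exterior of $K$, with the longitude of $K$ in place of the meridian.
The manifold $E(n)_K$ is simply connected \cite{FS}.
So Corollary \ref{cor-link} applies in all cases.
\proofend

\begin{cor}\label{cor-exotic}
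Let $n\ge1$ and $l\ge10n$.
There are infinitely many pairwise non-diffeomorphic anti-self-dual manifolds which are homeomorphic to $(2n-1)\CP^2\#l\bCP$.
\end{cor}

\noindent Proof.
Put $k=l-10n+1$.
By Freedman's theorem, $E(n)_K\#k\bCP$ has the stated homeomorphism type.
For $n\ge2$ the Seiberg--Witten invariant of $E(n)_K$ is $(t-t^{-1})^{n-2}\Delta_K(t^2)$, where $\Delta_K$ is the Alexander polynomial \cite{FS}.
The non-zero values of the invariant are unchanged by blowing up.
They are unbounded as $K$ runs over the twist knots, so infinitely many diffeomorphism types occur.
For $n=1$ we use the $k$-fold blow-ups of the Dolgachev surfaces, which have infinitely many diffeomorphism types \cite{FM}.
\proofend

\vsp\noindent\textbf{(5.3)}
We close with three examples.

\begin{example}{\rm
Let $Y=T^3$ and $\iota=-1$.
Then $M(Y,\iota)$ is the K3 surface.
So $K3\#k\bCP$ admits anti-self-dual metrics for $k=1$ and $k=2$, which are the values missing between the Ricci-flat case $k=0$ and the range $k\ge3$ of \cite{DF}.
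}\end{example}

\begin{example}{\rm
For $M=E(1)$, Corollary \ref{cor-ell} gives anti-self-dual metrics on $\CP^2\#10\bCP$, where scalar-flat K\"ahler metrics were found in \cite{RS}.
It gives them equally on the one-point blow-up of every Dolgachev surface and of every $E(1)_K$.
All of these are homeomorphic to $\CP^2\#10\bCP$.
}\end{example}

\begin{example}{\rm
Let $Y_1$ be any rational homology 3-sphere, and let $\iota$ interchange two oppositely oriented copies of $Y_1$.
Then $M(Y,\iota)=Y_1\times S^1$.
Reversing the orientation, we see that $(Y_1\times S^1)\#\CP^2$ always admits a self-dual metric.
Suppose now that $Y_1$ has Nil geometry.
An anti-self-dual metric on $Y_1\times S^1$ would be conformally flat, since the signature is zero.
By Goldman \cite{Go}, a closed conformally flat manifold with virtually nilpotent fundamental group is finitely covered by a sphere, a torus or a Hopf manifold.
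This is not the case for $Y_1\times S^1$.
Hence Theorem \ref{thm-main} is false for $k=0$.
}\end{example}

\begin{thebibliography}{99}

\bibitem{AV} A. Ache and J. Viaclovsky, {\em Asymptotics of the self-dual deformation complex}, J. Geom. Anal. {\bf25} (2015), 951--1000.

\bibitem{DL} J. Dinkelbach and B. Leeb, {\em Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. {\bf13} (2009), 1129--1173.

\bibitem{Do} J. Dodziuk, {\em Eigenvalues of the Laplacian on forms}, Proc. Amer. Math. Soc. {\bf85} (1982), 437--443.

\bibitem{DF} S. Donaldson and R. Friedman, {\em Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity {\bf2} (1989), 197--239.

\bibitem{FS} R. Fintushel and R. Stern, {\em Knots, links, and 4-manifolds}, Invent. Math. {\bf134} (1998), 363--400.

\bibitem{Fl} A. Floer, {\em Self-dual conformal structures on $l\CP^2$}, J. Differential Geom. {\bf33} (1991), 551--573.

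\bibitem{FM} R. Friedman and J. Morgan, {\em On the diffeomorphism types of certain algebraic surfaces I}, J. Differential Geom. {\bf27} (1988), 297--369.

\bibitem{Go} W. Goldman, {\em Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds}, Trans. Amer. Math. Soc. {\bf278} (1983), 573--583.

\bibitem{GS} R. Gompf and A. Stipsicz, {\em 4-Manifolds and Kirby Calculus}, Graduate Studies in Math. {\bf20}, Amer. Math. Soc., 1999.

\bibitem{HK} C. Hodgson and S. Kerckhoff, {\em Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. {\bf48} (1998), 1--59.

\bibitem{Ho} N. Honda, {\em Equivariant deformations of LeBrun's self-dual metrics with torus action}, arXiv:math/0504047.

\bibitem{Ki} J. Kim, {\em On the scalar curvature of self-dual manifolds}, Math. Ann. {\bf297} (1993), 235--251.

\bibitem{KS} A. Kovalev and M. Singer, {\em Gluing theorems for complete anti-self-dual spaces}, Geom. Funct. Anal. {\bf11} (2001), 1229--1281.

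\bibitem{LB91} C. LeBrun, {\em Explicit self-dual metrics on $\CP^2\#\cdots\#\CP^2$}, J. Differential Geom. {\bf34} (1991), 223--253.

\bibitem{LB91b} C. LeBrun, {\em Anti-self-dual Hermitian metrics on blown-up Hopf surfaces}, Math. Ann. {\bf289} (1991), 383--392.

\bibitem{LS} C. LeBrun and M. Singer, {\em A Kummer-type construction of self-dual 4-manifolds}, Math. Ann. {\bf300} (1994), 165--180.

\bibitem{Lu} F. Luo, {\em M\"obius cone structures on 3-dimensional manifolds}, J. Differential Geom. {\bf41} (1995), 319--341.

\bibitem{My} R. Myers, {\em Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. {\bf49} (1993), 115--127.

\bibitem{NZ} W. Neumann and D. Zagier, {\em Volumes of hyperbolic three-manifolds}, Topology {\bf24} (1985), 307--332.

\bibitem{RS} Y. Rollin and M. Singer, {\em Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. {\bf162} (2005), 235--270.

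\bibitem{Ta} C. H. Taubes, {\em The existence of anti-self-dual conformal structures}, J. Differential Geom. {\bf36} (1992), 163--253.

\bibitem{Th} W. Thurston, {\em The Geometry and Topology of Three-Manifolds}, lecture notes, Princeton University, 1980.

\bibitem{Th82} W. Thurston, {\em Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. {\bf6} (1982), 357--381.

\end{thebibliography}

\end{document}
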